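# Uniform monodromy over function fields and the geometric conjectures of Coleman and Shafarevich

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polarizable integral variation of Hodge structure has only finitely many adelic monodromy groups, up to conjugacy, on curves of bounded gonality. This gives a uniform open image theorem for abelian varieties of every dimension over complex function fields of bounded degree. We deduce function field analogues of Coleman's conjecture on endomorphism rings, of the uniform isogeny and Frey–Mazur conjectures, and of the conjectures of Shafarevich and Várilly-Alvarado on K3 surfaces.

## 1. Introduction

Coleman's conjecture, formulated by Bruin, Flynn, González and Rotger [BFGR], predicts that abelian varieties of bounded dimension over number fields of bounded degree have only finitely many endomorphism rings. They study it through the geometry of Shimura curves in Hilbert modular surfaces. The conjecture is known for CM abelian varieties [OS]. It implies the conjectures of Shafarevich and Várilly-Alvarado on Néron–Severi lattices and Brauer groups of K3 surfaces [OSZ].

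We prove the analogues of these conjectures over finite extensions of $\mathbb C(t)$. They follow from one theorem on monodromy. For $\Delta\subset GL_r(\mathbb Z)$, let $\widehat\Delta$ be its closure in $GL_r(\widehat{\mathbb Z})$.

**Theorem A.** *Let $\mathbb V$ be a polarizable $\mathbb Z$-variation of Hodge structure on a smooth connected quasi-projective complex variety $X$, with monodromy group $\Gamma\subset GL_r(\mathbb Z)$. Fix $d$. Let $f:U\to X$ range over all morphisms from smooth connected curves of gonality at most $d$, and let $\Gamma_f\subset\Gamma$ be the monodromy group of $f^*\mathbb V$. Then the groups $\widehat\Gamma_f$ fall into finitely many $\Gamma$-conjugacy classes.*

No bound is imposed on the genus of $U$, its number of punctures, or the degree of $f$.

An abelian variety $A$ over $K=\mathbb C(U)$ has a monodromy representation on the first homology $V_A$ of a smooth fibre. We say that $A$ has *no unitary part* if $V_A\otimes\mathbb C$ has no nonzero subrepresentation with bounded image. As recalled in §6, this holds in each of the following cases:

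* $\dim A\le3$ and $A_{\bar K}$ has no isotrivial factor;
* no simple factor of $A_{\bar K}$ has potentially good reduction everywhere;
* $A$ is non-isotrivial and has multiplication by a totally real field of degree $\dim A$.

**Theorem B.** *Fix $g$ and $d$. Let $K$ range over the extensions of $\mathbb C(t)$ of degree at most $d$, and $A,B$ over the $g$-dimensional abelian varieties over $K$.*

1. *The images of $\operatorname{Gal}(\bar K/K)$ acting on the torsion of $A$ fall into finitely many conjugacy classes in $GL_{2g}(\widehat{\mathbb Z})$.*

*Moreover, there is $N=N(g,d)$ such that the following hold for $A$ with no unitary part.*

2. *(Coleman.) Only finitely many rings occur as $\operatorname{End}_L(A)$, where $L/K$ is any field extension.*
3. *(Uniform isogeny.) If $A$ and $B$ are $K$-isogenous, there is a $K$-isogeny $A\to B$ of degree at most $N$.*
4. *(Frey–Mazur.) If $A[m]\cong B[m]$ as Galois modules for some $m>N$, then $A$ and $B$ are $K$-isogenous.*

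Thus the analogue of Coleman's conjecture holds for all abelian surfaces and threefolds without isotrivial factor. In dimension four, excluding isotrivial factors no longer suffices (Example 7).

**Theorem C.** *Fix $d$. As $S$ ranges over the non-isotrivial K3 surfaces over fields $K$ with $[K:\mathbb C(t)]\le d$, only finitely many lattices occur as $\operatorname{NS}(S_{\bar K})$, and the order of $\operatorname{Br}(S_{\bar K})^{\operatorname{Gal}(\bar K/K)}$ is bounded.*

**Corollary D.** *Fix $g$ and $d$. For all but finitely many totally real fields $F$ of degree $g$, every curve of gonality at most $d$ on the Hilbert modular variety of $F$ parametrizes abelian varieties whose endomorphism algebra is strictly larger than $F$. For $g=2$, every such curve is a modular or Shimura curve.*

The constants are ineffective, and we do not prove the conjectures over number fields.

### Previous results

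Faltings [Fa] and Deligne [De2] proved finiteness of monodromy over a fixed punctured curve. Growth of gonality in congruence covers of a fixed curve $X$ is due to Abramovich [Ab] for modular curves, and to Cadoret–Tamagawa [CT] and Ellenberg–Hall–Kowalski [EHK] more generally. For higher-dimensional moduli, the best results I know are these.

* Hwang–To [HT] bound full level structures.
* Bakker–Tsimerman prove the Frey–Mazur statement for elliptic curves [BT1], and bound torsion in the presence of real multiplication [BT2].
* Li [Li] shows that curves of bounded genus on certain compact Shimura surfaces of large discriminant are special.
* Looper–Yap [LY] bound $A(K)_{\rm tors}$ in terms of $g$ and $d$ when $A$ has trivial trace, and Gao–Gu [GG] give explicit bounds.

The Galois image determines $A(K)_{\rm tors}$, so Theorem B(1) contains the qualitative torsion theorem of [LY]. To my knowledge, Theorem B(1)–(4) is new already for abelian surfaces.

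### Method

We reduce to rational curves. By an Arakelov inequality, a rational curve has many punctures with nontrivial local monodromy. This starting point is shared with Hindry–Silverman [HS] and [LY]. The main new ingredient, Theorem 5, says that outside a fixed exceptional set many such punctures force the closure of the monodromy to contain one of finitely many large subgroups.

Theorem 5 is in the spirit of Nori's weak Lefschetz theorem [No1] and its $L^2$ proof by Napier–Ramachandran [NR]. We construct a singular metric on all congruence covers at once, by Noetherian induction on subgroups. The analytic step of the induction is Proposition 3.

## 2. Congruence-closed subgroups

Put $\operatorname{cl}(\Delta)=\widehat\Delta\cap GL_r(\mathbb Z)$, and call $\Delta$ *closed* if $\Delta=\operatorname{cl}(\Delta)$. The groups $\Delta$ and $\operatorname{cl}(\Delta)$ have the same adelic and Zariski closures. We use three standard facts.

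**(G1)** Every subgroup $\Delta\subset GL_r(\mathbb Q)$ has a finitely generated subgroup with the same Zariski closure. Indeed, take a finitely generated subgroup whose Zariski closure $H$ has maximal dimension. Then $\Delta$ normalizes $H^0$ and is locally finite modulo $H^0$, hence finite modulo $H^0$ by Minkowski's bound.

**(G2)** A surjection of linear $\mathbb Q$-groups maps arithmetic subgroups to arithmetic subgroups [PR, Theorem 4.1].

**(G3)** Let $P$ be a connected, simply connected, perfect $\mathbb Q$-group. A Zariski-dense subgroup of $P(\mathbb Q)$ that is relatively compact in $P(\mathbb A_f)$ has open closure there. This is strong approximation [No2, Theorem 5.4], combined with (G1).

**Lemma 1.** *Every ascending chain $\Delta_1\subset\Delta_2\subset\cdots$ of closed subgroups of $GL_r(\mathbb Z)$ is stationary.*

*Proof.* By (G1) we may assume that all $\Delta_i$ have the same Zariski closure $H$. Let $P$ be the last term of the derived series of $H^0$. The group $\Delta_i\cap P$ is closed. It is Zariski dense in $P$, since it contains an iterated commutator subgroup of $\Delta_i\cap H^0$. By (G2) and (G3), applied to the simply connected cover of $P$, it has finite index in $P(\mathbb Z)$. So the groups $\Delta_i\cap P$ stabilize.

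The quotient $H(\mathbb Z)/P(\mathbb Z)$ is a virtually solvable group of integer matrices, hence virtually polycyclic by Mal'cev's theorem. So the images of the $\Delta_i$ in it also stabilize. ∎

## 3. Extending positive metrics on infinite covers

### 3.1. Definitions

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *pair* $(\bar X,D)$ is a smooth connected projective variety of dimension $n\ge1$ with a simple normal crossings divisor $D=\bigcup D_i$. Put $X=\bar X\setminus D$. An *alteration* $h:(\bar X',D')\to(\bar X,D)$ is a generically finite surjective morphism with $h^{-1}(D)\subset D'$.

Let $\omega$ be a Kähler form on $\bar X$ with rational class. An *$\varepsilon$-alteration*, for rational $\varepsilon>0$, is an alteration together with a rational Kähler form $\omega'\ge h^*\omega$ such that $(1+\varepsilon)h^*[\omega]-[\omega']$ is the class of an effective $\mathbb Q$-divisor. Every alteration carries such a form. Indeed, $h^*[\omega]$ is big, so there is a rational Kähler form $\omega_1$ with $h^*[\omega]-[\omega_1]$ effective, and we may take
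$$\omega'=(1+\varepsilon/2)h^*\omega+(\varepsilon/2)\omega_1. \tag{1}$$

A *chart* is a unit polydisc $U\subset\bar X$ with coordinates $z_1,\dots,z_n$ that are rational functions on $\bar X$. We require that, on a neighbourhood of the closure of $U$, they are still coordinates and $D=\{z_1\cdots z_m=0\}$. Write $U(\rho)$ for the closed polydisc of radius $\rho$. An *atlas* is a finite set of charts such that the interiors of the $U(1/2)$ cover $\bar X$.

Let $Y\to X$ be a covering space with countable fibres. Let $p:\bar Y\to\bar X$ be the space of germs, at points $x\in\bar X$, of sections of $Y$ over $U\setminus D$, where $U$ is a neighbourhood of $x$. Then $\bar Y$ is a Hausdorff complex manifold, $p$ is a local biholomorphism, and $Y=\bar Y\setminus p^{-1}(D)$. For an alteration we put $Y'=Y\times_XX'$ and form $\bar Y'$ in the same way. There is a natural map $\bar Y\times_{\bar X}\bar X'\to\bar Y'$, so relatively compact sets pull back to relatively compact sets.

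A *sheet* over a chart $U$ is a connected component $W$ of $p^{-1}(U\setminus D)$. Write $z_j=e^{\tau_j}$ for $j\le m$. Then $W$ is the quotient of the universal cover of $U\setminus D$ by the translations $\tau\mapsto\tau+2\pi i\lambda$, with $\lambda$ in a subgroup $\Lambda\subset\mathbb Z^m$. Call $j$ *unramified* on $W$ if the $j$-th basis vector lies in $\Lambda$. The closure $\bar W$ of $W$ in $p^{-1}(U)$ is obtained by allowing $z_j=0$ for the unramified $j$.

For each sheet choose a basis $a_1,\dots,a_s$ of $\Lambda^\perp\subset\mathbb Z^m$, and put
$$\zeta=(\langle a_l,\tau\rangle)_l:\bar W\to\mathbb C^s,\qquad W[R]=\{y\in W: p(y)\in U(1/2),\ |\zeta(y)|\le R\}.$$

**Lemma 2.** *Fix an atlas.*

*(a) Given finitely many sheets $W$, there is an alteration such that the preimages of the sets $W[R]$ are relatively compact in $\bar Y'$ for every $R$.*

*(b) For any alteration, each point of $\bar Y'$ has a neighbourhood whose intersection with $Y'$ maps into some $W[R]$.*

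*Proof.* (a) It suffices to treat one sheet. Let $e=[\Lambda^{\perp\perp}:\Lambda]$. Choose the alteration so that each $z_j$ has an $e$-th root in $\mathbb C(\bar X')$ and each monomial $z^{a_l}$ defines a morphism $\bar X'\to\mathbb P^1$.

Take a sequence in the preimage of $W[R]$ whose projection converges to $x'\in\bar X'$. The $z^{a_l}$ are finite and nonzero at $x'$, hence are units on a small chart $U'$ centred there. So the image of $\pi_1(U'\setminus D')$ in $\mathbb Z^m$ lies in $\Lambda^{\perp\perp}\cap e\mathbb Z^m\subset\Lambda$. The pull-back of $W$ therefore extends in $\bar Y'$ to a disjoint union of copies of $U'$. On each copy $\zeta$ is a branch of $(\log z^{a_l})_l$, and each branch occurs finitely often. Only finitely many copies meet $\{|\zeta|\le R\}$ over $U'(1/2)$, so the sequence has a convergent subsequence.

(b) The point is given by a section over $U'\setminus D'$, where $U'$ maps into some $U(1/2)$. This section maps into one sheet. The rational functions $z^{a_l}$ have single-valued logarithms on $U'\setminus D'$. Hence they are units on $U'$, and $\zeta$ is locally bounded. ∎

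A *log function* on $\bar Y$ is a smooth real function on $Y$ that near each point of $\bar Y$ has the form
$$\sum_{j\le m} c_j\log|z_j|^2+\text{smooth},\qquad c_j\in\mathbb Q_{\ge0}.$$
Its support is taken in $\bar Y$. Its $dd^c$, computed on $Y$, extends smoothly to $\bar Y$. It has *finite type* if, for some atlas, its restrictions to the sheets over each chart $U$ are pulled back from finitely many log functions defined near the closure of $U$. Under alterations, log functions pull back to log functions and compact support is preserved.

### 3.2. The extension theorem

**Proposition 3.** *Suppose that every component of $Y$ has infinite degree over $X$. Let $\omega$ be a rational Kähler form on $\bar X$ and $\varphi$ a log function of finite type on $\bar Y$. Suppose that, for some $0<c\le1$,
$$\omega+dd^c\varphi\ge c\,\omega$$
outside a compact set $\mathcal K\subset\bar Y$. Then for every rational $\varepsilon>0$ there are an $\varepsilon$-alteration, a compactly supported log function $v$ on $\bar Y'$, and $c'>0$ such that
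$$\omega'+dd^c(\varphi+v)\ge c'\omega'\quad\text{on all of }Y'.$$*

An inequality $\omega+dd^c\varphi\ge c\omega$ implies $\omega'+dd^c\varphi\ge c\omega'$ on any $\varepsilon$-alteration. We use this without comment.

The proof shows that suitable $L^2$ sections have a compact base locus and decay at infinity. Their logarithm can then be cut off.

**Step 1. The Hilbert spaces.**

Local fundamental groups at $D$ are abelian. Hence, for $x\in X$ in a small neighbourhood $T_i$ of $D_i$, the meridian of $D_i$ is a well-defined element of $\pi_1(X,x)$. Metrize $\mathcal O(D_i)$ so that its canonical section satisfies $|\sigma_i|\le1$, with equality outside a compact subset of $T_i$. Fix an atlas witnessing that $\varphi$ has finite type, so fine that each chart meeting $D_i$ lies in $T_i$.

At points of $Y$ over $T_i$ that are fixed by the meridian, put $\ell_i=\log|\sigma_i|^2$ and $t_i=1$. At all other points put $\ell_i=0$ and $t_i=1-\log|\sigma_i|^2$. Let $\ell=\sum\ell_i$ and $t=\sum t_i$. The $t_i$ are smooth on $\bar Y$, and $dd^ct_i$ and $dd^c\ell_i$ are bounded by multiples of $\omega$.

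For large $C_0$,
$$\gamma=C_0\omega-\sum dd^c\log t_i\ \ge\ \omega+\sum t_i^{-2}dt_i\wedge d^ct_i$$
is a Kähler form on $\bar Y$. It is complete. A Cauchy sequence has convergent projection, eventually stays in one $\bar W$, and has bounded $t$, so it converges.

Let $k$ be a large, sufficiently divisible integer, and $L$ a Hermitian line bundle on $\bar X$ with curvature $k\omega$. Metrize $K_{\bar X}(D)$; we take $k$ so large that its curvature is at most $(k\varepsilon/2)\omega$. Let $E$ be the divisor on $\bar Y$ whose multiplicities are the logarithmic coefficients of $k\varphi$. Put
$$M=p^*(L\otimes K_{\bar X}(D))(-E)=K_{\bar Y}\otimes\mathcal N,\qquad \mathcal N=p^*(L(D))(-E).$$
Give $M$ the smooth metric $|\cdot|^2$ obtained by multiplying the pulled-back metric by $e^{-k\varphi}$. By finite type, $M$ has on each $\bar W$ a holomorphic frame whose norm is bounded above and below independently of $W$.

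For $0<\delta\le1$ put
$$\Phi_\delta=k\varphi-\ell-\sum\log t_i+\delta t .$$
The metric of $L$ multiplied by $e^{-\Phi_\delta}$ is a smooth metric on $\mathcal N$. Let $\mathcal H_\delta$ be the space of holomorphic $\mathcal N$-valued $n$-forms that are $L^2$ for this metric, and put
$$B_\delta(y)=\sup\{|s(y)|^2: s\in\mathcal H_\delta,\ \|s\|_\delta\le1\}.$$
This is nondecreasing in $\delta$.

On a sheet, use the coordinates $\tau_j$ for ramified $j$ and $z_j$ for the other indices. The integrand of $\|s\|_\delta^2$ is uniformly comparable to $|s|^2e^{-\delta t}\prod t_i$ times Lebesgue measure. For $y$ over $U(1/2)$, let $P(y)$ be the polydisc of radius $1/4$ about $y$ in these coordinates. The mean value inequality gives
$$|s(y)|^2\le Ce^{\delta t(y)}\,\|s\|^2_{\delta,P(y)}. \tag{2}$$

**Step 2. A uniform bound on obstructions.**

Fix a relatively compact open set $\Omega_0\supset\mathcal K$.

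**Lemma 4.** *For large $k$ there is an integer $N$ with the following property. Given $\delta$ and sheets $W_0,\dots,W_N$, not necessarily distinct, let $R_0,\dots,R_N$ exceed a suitable constant depending on these data. Let $y_i\in W_i[R_i]$, and put
$$q_i=|z-z(y_i)|^2+R_i^{-2}|\zeta-\zeta(y_i)|^2,\qquad Q_i=\{y\in\bar W_i:q_i(y)\le1/16\}.$$
If the $Q_i$ are disjoint from each other and from $\Omega_0$, then $\max_iB_\delta(y_i)$ is bounded below by a positive constant depending only on $\delta$, the $W_i$ and the $R_i$.*

*Proof.* Choose a smooth nondecreasing function $\theta$ on $(0,\infty)$ with $\theta(q)=\log q$ near $0$ and $\theta(q)=0$ for $q\ge1/64$. For $\xi>0$ put $\psi=n\theta(q_i+\xi)$ on $Q_i$ and $\psi=0$ elsewhere. On $Q_i$,
$$dd^c\psi\ge-C(\omega+R_i^{-2}dd^c|\zeta|^2), \tag{3}$$
where $C$ is independent of $\xi$, the sheets and the points.

We add a weight to absorb the last term. Let $F$ be the convex function with $F(0)=F'(0)=0$ and $F''(x)=(1+x^2)^{-3/4}$. Its derivative is bounded. For each chosen basis vector $a=(a^j)$ of each $W_i$, put $x_a=\sum_j a^jt_j$, identifying the index $j$ with the corresponding component of $D$. This is a smooth function on all of $\bar Y$.

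Put $\kappa=\eta\sum_aF(x_a)$. Choose $\eta>0$ so small that $0\le\kappa\le\delta t/2$, that $\|\kappa\|_{C^2(\Omega_0)}\le1$, and that
$$dd^c\kappa\ge-\omega+\eta\sum_aF''(x_a)\,dx_a\wedge d^cx_a .$$
For a basis vector $a_l$ of $W_i$, the function $x_{a_l}+2\operatorname{Re}\zeta_l$ on $W_i$ is pulled back from a smooth function on the closed chart. On $Q_i$ we therefore have $F''(x_{a_l})\gg R_i^{-3/2}$, and
$$dx_{a_l}\wedge d^cx_{a_l}\ge\tfrac12dd^c|\zeta_l|^2-O(\omega).$$
Since $R^{-2}=o(R^{-3/2})$, (3) gives $dd^c(\kappa+\psi)\ge-(C+2)\omega$ once the $R_i$ are large.

Now metrize $\mathcal N$ with the weight $\Psi=\Phi_{\delta/2}+\kappa+\psi$, which satisfies $\Psi\le\Phi_\delta$. The curvature is at least
$$k(\omega+dd^c\varphi)+\gamma-C_1\omega,$$
where $C_1$ is independent of $k$ and of all the choices in the lemma. Fix $k\ge C_1/c$. The curvature is then at least $\gamma$ outside $\mathcal K$, and is uniformly bounded below on $\mathcal K$.

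Put $\mathcal Q(\alpha)=\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2$. For $\mathcal N$-valued $(n,1)$-forms, the Bochner–Kodaira–Nakano inequality gives the classical fundamental estimate (cf. [MM, Chapter 3])
$$\|\alpha\|^2\le\mathcal Q(\alpha)+C_2\|\alpha\|^2_{\mathcal K}.$$
By completeness it holds on the whole domain of $\mathcal Q$.

On $\Omega_0$ we have $\psi=0$, and the weights differ from a fixed one by a $C^2$-bounded family. By Gårding's inequality and Rellich's lemma, there is a fixed number $N$ of linear conditions on $\alpha$ that force
$$C_2\|\alpha\|_{\mathcal K}^2\le\tfrac12(\mathcal Q(\alpha)+\|\alpha\|^2).$$
Under these conditions $\|\alpha\|^2\le3\mathcal Q(\alpha)$. So the spectral subspace $\mathcal E$ of the $\bar\partial$-Laplacian $\square$ for the interval $[0,1/3)$ has dimension at most $N$. If $\alpha$ is $\bar\partial$-closed and orthogonal to $\mathcal E$, then $u=\bar\partial^*\square^{-1}\alpha$ satisfies $\bar\partial u=\alpha$ and $\|u\|^2\le3\|\alpha\|^2$.

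Let $g_i$ be the chosen frame of $M$ on $\bar W_i$ multiplied by $\chi(q_i)$, where $\chi=1$ on $[0,1/64]$ and $\chi=0$ on $[1/32,\infty)$. The norms $\|g_i\|_\delta$ and $\|\bar\partial g_i\|_\Psi$ are bounded independently of $y_i$ and $\xi$. Indeed:

* $\psi=0$ on the support of $\bar\partial g_i$, and $|\bar\partial\chi(q_i)|_\gamma=O(1+t)$;
* on $Q_i$ the function $\zeta$ is bounded, so $\operatorname{Im}\tau$ lies in a fixed compact subset of $\mathbb R^m/2\pi\Lambda$;
* the factor $e^{-\delta t/2}$ makes the integrals over the ramified $\operatorname{Re}\tau_j$ converge.

Choose a unit vector $(b_i)\in\mathbb C^{N+1}$ with $\sum b_i\bar\partial g_i$ orthogonal to $\mathcal E$, and solve $\bar\partial u=\sum b_i\bar\partial g_i$ as above. Let $\xi\to0$, and pass to a limit of $(b_i)$ and a weak limit of $u$. By monotone convergence the bound on $u$ persists for $\xi=0$. Then $e^{-\psi}$ is not integrable at $y_i$, while $u$ is holomorphic there, so $u(y_i)=0$. Thus $s=\sum b_ig_i-u$ lies in $\mathcal H_\delta$, has bounded norm, and satisfies $|s(y_i)|\gg|b_i|$. ∎

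**Step 3. Locating the base points.**

A *$\delta$-null sequence* in a sheet $W$ is a sequence in some $W[R]$ along which $\zeta$ converges and $B_\delta\to0$. It remains null when $\delta$ decreases.

*(i) Only finitely many sheets contain a $\delta$-null sequence for some $\delta$.*

Otherwise infinitely many of them lie over one chart $U$. Only finitely many sheets meet $\Omega_0$ over $U(3/4)$. Choose $N+1$ of the others, a common small $\delta$, and large $R_i$. The sets $Q_i$ lie over $U(3/4)$ in distinct sheets, and Lemma 4 is contradicted.

*(ii) For fixed $\delta$ and $W$, the limits of $\zeta$ along $\delta$-null sequences are bounded.*

Otherwise choose limits $\zeta^{(0)},\dots,\zeta^{(N)}$ with $|\zeta^{(0)}|$ large and $|\zeta^{(i+1)}|\ge10|\zeta^{(i)}|$. Take $W_i=W$ and $R_i=2|\zeta^{(i)}|$. Far along the sequences, $Q_i$ lies in $\{|\zeta^{(i)}|/3\le|\zeta|\le2|\zeta^{(i)}|\}$. Also $\zeta$ is bounded on the part of $\bar W\cap\Omega_0$ over $U(3/4)$. Again Lemma 4 is contradicted.

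**Step 4. Gluing.**

Apply Lemma 2(a) to the sheets in (i). The resulting alteration does not depend on $\delta$. Define $\omega'$ by (1), and define $t',\ell'$ on $Y'$ as in Step 1. Since $t'-\ell'=\sum(1-\log|\sigma_i'|^2)$, there is $C_3$ with $t\le C_3(t'-\ell')$ on $Y'$. Choose $\delta'>0$, and then $\delta>0$, such that
$$\delta'dd^ct'\le(\varepsilon/4)\omega_1,\qquad C_3\delta<\min(1,\delta').$$

Let $M'$ be the pull-back of $L\otimes K_{\bar X}(D)$ to $\bar Y'$, twisted down by the divisor of logarithmic coefficients of $k\varphi$ on $\bar Y'$. By (2), elements of $\mathcal H_\delta$ have poles of order less than one along the boundary. So they extend to holomorphic sections of $M'$, and the unit ball of $\mathcal H_\delta$ is locally uniformly bounded on $\bar Y'$.

Their common zero set is compact. Indeed, by Cauchy's estimates $B_\delta\to0$ along any sequence in $Y'$ tending to a common zero. By Lemma 2(b), a subsequence maps to a $\delta$-null sequence. By (i) and (ii), this eventually lies in one of finitely many fixed sets $W[R]$, whose preimages are relatively compact.

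Choose a relatively compact open set $\Omega\subset\bar Y'$ containing the common zero set and the closure of the preimage of $\mathcal K\cap Y$. Choose finitely many $s_\nu\in\mathcal H_\delta$ with no common zero on $\partial\Omega$. The image of $\pi_1(X')$ has finite index in $\pi_1(X)$, so every component of $\bar Y'$ is noncompact. A component meeting $\Omega$ therefore meets $\partial\Omega$, and the $s_\nu$ do not all vanish identically on it. Put
$$G=\frac1k\log\sum|s_\nu|^2-\delta't'+\text{const},$$
with the constant chosen so that $G>1$ on $\partial\Omega$. Our choices give
$$\omega'+dd^c(\varphi+G)\ge(\varepsilon/4)\omega_1 .$$

We claim that $G\to-\infty$ at infinity in $\bar Y'$. Take a sequence $y_\mu\in Y'$ with no accumulation point in $\bar Y'$, and let $s$ be one of the $s_\nu$. Passing to a subsequence, we may assume that the $y_\mu$ lie over $U'(1/2)$ for one small chart $U'$, in sheets with the same set $J$ of unramified indices.

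By the maximum principle, $|s(y_\mu)|\le C|s(y_\mu^*)|$, where $y_\mu^*$ is obtained by moving the coordinates $z_j$, $j\in J$, to suitable points with $|z_j|=1/2$. Here $\ell'(y_\mu^*)=O(1)$ and $t'(y_\mu^*)=t'(y_\mu)+O(1)$. After passing to a further subsequence there are two cases.

* If $t'(y_\mu)\to\infty$, then (2) gives $|s(y_\mu)|^2e^{-k\delta't'(y_\mu)}\to0$.
* If $t'(y_\mu)$ is bounded, the $y_\mu^*$ lie over a compact subset of $X'$ and have no accumulation point. Their images in $Y$ lie over a compact subset of $X$ and have no accumulation point. Since $s$ is $L^2$, (2) gives $|s(y_\mu^*)|\to0$.

This proves the claim.

Let $\beta$ be a smooth convex function with $\beta(x)=0$ for $x\le-1$ and $\beta(x)=x$ for $x\ge1$. Put $v=G$ on $\Omega$ and $v=\beta(G)$ outside $\Omega$. Then $v$ has compact support. Outside $\Omega$, the form $\omega'+dd^c(\varphi+v)$ dominates a convex combination of $\omega'+dd^c(\varphi+G)$ and $\omega'+dd^c\varphi$. So it is at least $c'\omega'$ everywhere, for some $c'>0$.

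It remains to make $v$ a log function. Let $\mathcal I$ be the ideal generated by the $s_\nu$ on $\Omega$, extended by the unit ideal. Its zero set is compact and nowhere dense. The finite products $\prod_{y\mapsto x}\mathcal I_y$ therefore define a nonzero coherent ideal on $\bar X'$, which is algebraic by GAGA. Take a log resolution of this ideal together with $D'$, and add its divisor to the boundary. A factor of an invertible ideal is invertible, so $v$ becomes a log function.

We have used two $\varepsilon$-alterations. As $\varepsilon$ is arbitrary, Proposition 3 follows. ∎

## 4. A Lefschetz theorem for curves with many punctures

This section uses no Hodge theory.

**Theorem 5.** *Let $(\bar X,D)$ be a pair, $\mathcal L$ an ample line bundle, and $\mathbb V$ a local system on $X$ with monodromy group $\Gamma\subset GL_r(\mathbb Z)$. Let $\varepsilon>0$. There are a proper closed subvariety $Z\supset D$ and finitely many nontrivial subgroups $H_1,\dots,H_b\subset\operatorname{cl}(\Gamma)$, each normalized by a finite-index subgroup of $\Gamma$, with the following property.*

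*Let $f:C\to\bar X$ be a nonconstant map from a smooth connected projective curve, with $f(C)\not\subset Z$. If $f^*\mathbb V$ has nontrivial local monodromy at $\varepsilon\deg f^*\mathcal L$ or more points, then $\operatorname{cl}(\Gamma_f)$ contains some $H_i$.*

*Proof.*

**The covering space of subgroups.** By Lemma 1, every closed subgroup of $\operatorname{cl}(\Gamma)$ is the closure of a finitely generated group, so there are countably many. The group $\Gamma$ acts on them by conjugation. Let $\mathcal S\to X$ be the associated covering, with points written $(x,H)$. Inclusion and the join $\operatorname{cl}\langle H,H'\rangle$ are preserved by parallel transport.

Lemma 1 also allows us to define a conjugation-invariant ordinal
$$\operatorname{rk}H=\sup\{\operatorname{rk}H'+1:H'\supsetneq H\}.$$
Larger groups have strictly smaller rank. Call $H$ *small* if each of its nontrivial closed subgroups has infinitely many $\Gamma$-conjugates. Closed subgroups of small groups are small. We keep these definitions, relative to the original $\Gamma$, after pulling $\mathcal S$ back by alterations.

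For a compactly supported log function $u$ on $\bar{\mathcal S}$, put
$$\Sigma u(x,H)=\sum_{H'\subset H}u(x,H').$$
By compactness there is an atlas such that, near the closure of each chart, the support of $u$ lies in finitely many sections of $\bar{\mathcal S}$. Call the joins of subsets of these sections *basic*. There are finitely many basic sections.

On a sheet of $\mathcal S$, the set of those supporting sections that are contained in $H$ is constant. Their join is a basic section $H^\flat\subset H$, and throughout the sheet
$$\Sigma u(x,H)=\Sigma u(x,H^\flat). \tag{4}$$
In particular $\Sigma u$ is a log function of finite type.

**The initial poles.** Choose $\lambda>0$ with $\lambda\mathcal L-D$ ample, and put $m_0=2\lambda/\varepsilon$. For $f$ as in the theorem, at most $(\varepsilon/2)\deg f^*\mathcal L$ points have multiplicity greater than $m_0$ in $f^*D$. So at least $(\varepsilon/2)\deg f^*\mathcal L$ points have nontrivial local monodromy and multiplicity at most $m_0$. Call these points *marked*.

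Consider a connected component $T$ of an intersection $\bigcap_{j\in J}D_j$, and positive integers $a_j$ with $\sum a_j\le m_0$. Suppose that the product of the meridians, raised to the powers $a_j$, has nontrivial monodromy. The closed subgroup generated by this monodromy defines a section of $\bar{\mathcal S}$ over a neighbourhood of $T$. On this section place the function $\log\sum_{j\in J}|\sigma_j|^2$, multiplied by a cutoff that equals $1$ near $T$ and is supported close to $T$. Let $u_0$ be the sum of these finitely many functions.

After a log resolution of the strata $T$, the function $u_0$ is a compactly supported log function. It vanishes on the section $H=\{1\}$. If $w$ is a local coordinate at a marked point, then
$$\Sigma u_0(f(w),\operatorname{cl}\Gamma_f)\le\log|w|^2+O(1), \tag{5}$$
because the local monodromy belongs to $\Gamma_f$.

**The induction.** An *admissible datum* consists of:

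* an alteration $h:\bar X'\to\bar X$ dominating the above resolution;
* a rational Kähler form $\omega$ on $\bar X'$ such that $\varepsilon'h^*c_1(\mathcal L)-[\omega]$ is $\mathbb Q$-effective for some rational $\varepsilon'<\varepsilon/2$;
* a function $u$ on $\bar{\mathcal S}'$ that is the sum of $u_0$ and a compactly supported log function.

For an ordinal $\rho$, let $P(\rho)$ assert that some admissible datum and some $c>0$ satisfy
$$\omega+dd^c\Sigma u\ge c\,\omega \tag{6}$$
at every $(x,H)$ with $H$ small and $\operatorname{rk}H\ge\rho$. Taking $u=u_0$ proves $P(\operatorname{rk}\{1\})$. Let $\rho$ be the least ordinal for which $P(\rho)$ holds, and fix a datum witnessing it.

We claim that every basic section has rank at least $\rho$. Suppose not, and let $\rho'$ be the largest rank less than $\rho$ of a basic section. Let $H$ be small. If $\operatorname{rk}H^\flat>\rho'$, then $\operatorname{rk}H^\flat\ge\rho$, so (4) gives (6) at $(x,H)$. This applies whenever $\operatorname{rk}H>\rho'$. It also applies when $\operatorname{rk}H=\rho'$ and $H\ne H^\flat$.

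Let $Y\subset\mathcal S'$ consist of the small groups of rank $\rho'$. We have just shown that (6) holds on $Y$ outside the basic sections over the sets $U(1/2)$, hence outside a compact subset of $\bar Y$. The groups in $Y$ are nontrivial and small, so every component of $Y$ has infinite degree.

Apply Proposition 3 to $\varphi=\Sigma u|_Y$, with its parameter small enough to preserve admissibility. Extend the resulting $v$ by zero to the other components. Then $\Sigma v=v$ on groups of rank $\rho'$, and $\Sigma v=0$ on groups of larger rank. So $u+v$ proves $P(\rho')$, contradicting minimality.

The claim follows. By (4), inequality (6) therefore holds for every small $H$.

**Conclusion.** In each basic section that is not small, choose a nontrivial closed subgroup with finitely many $\Gamma$-conjugates. Let $H_1,\dots,H_b$ be all these conjugates. Let $Z$ be the image in $\bar X$ of $D'$ and of the effective divisor in the admissible datum.

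Suppose that $f$ satisfies the hypotheses but $\operatorname{cl}(\Gamma_f)$ contains no $H_i$. Choose a finite cover $C'\to C$, of degree $e$, on which $f$ lifts to $f':C'\to\bar X'$. The group $H=\operatorname{cl}(\Gamma_f)$ is invariant under monodromy along the curve. So
$$\phi=\Sigma u(f'(\cdot),H)$$
is a well-defined function on $C'$ minus finitely many points.

Every $H^\flat$ encountered along the curve is small, since $H$ contains no $H_i$. Thus $f'^*\omega+dd^c\phi\ge0$ by (4) and (6). Near each point $x\in C'$ we have $\phi=\nu_x\log|w|^2+\text{smooth}$, with $\nu_x\ge0$. Stokes' theorem gives
$$\sum_x\nu_x\le\int_{C'}f'^*\omega<\frac{\varepsilon}{2}\,e\deg f^*\mathcal L .$$
By (5), the points above each marked point contribute at least $e$ to the left side. This contradicts the number of marked points. ∎

## 5. Proof of Theorem A

### 5.1. Input from Hodge theory

We use the following known facts about polarizable $\mathbb Z$-variations.

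**(H1)** The identity component $G$ of the Zariski closure of the monodromy is semisimple and is normalized by the generic Mumford–Tate group [De1, Sc, An]. Hence every monodromy-stable $\mathbb Q$-ideal of $\operatorname{Lie}G$ defines a subvariation of $\operatorname{End}\mathbb V_{\mathbb Q}$.

**(H2)** The period map factors as a dominant morphism to an algebraic variety followed by a closed immersion [BBT, Theorem 1.1].

**(H3)** Suppose that $(\bar X,D)$ is a pair, $\mathcal L$ is ample, and the period map is generically immersive. There are $c>0$ and a proper closed set $Z\supset D$ such that every nonconstant $f:C\to\bar X$ with $f(C)\not\subset Z$ satisfies
$$c\deg f^*\mathcal L\le2g(C)-2+\#S,$$
where $S$ is the set of points with nontrivial local monodromy.

We recall why (H3) holds. Let $\eta$ be the curvature of the Griffiths bundle $\bigotimes_p\det F^p$. On an alteration with unipotent local monodromy, its canonical extension is big and has degree $\int\eta$ on curves not contained in the boundary [Gr, Sc, CKS]. So $\deg f^*\mathcal L\ll\int_Cf^*\eta$ outside a proper closed set. The variation extends to $C\setminus S$, and the Ahlfors–Schwarz lemma for horizontal maps bounds $\int_C f^*\eta$ by a constant times the hyperbolic area of $C\setminus S$ [Gr, Sc].

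**Proposition 6.** *Let $\mathbb W$ be a polarizable $\mathbb Z$-variation on $X$ whose fibre is a lattice in a nonzero semisimple $\mathbb Q$-Lie algebra $\mathfrak a$. Suppose that the Zariski closure of its monodromy lies between $\operatorname{Inn}(\mathfrak a)$ and $\operatorname{Aut}(\mathfrak a)$. Then there are a dense open $X^\circ\subset X$ and finitely many groups $H_i\subset\operatorname{Aut}(\mathfrak a)$ such that:*

* *the identity component of the Zariski closure of $H_i$ is a nontrivial normal subgroup of $\operatorname{Inn}(\mathfrak a)$;*
* *for every map $f$ from a dense Zariski open subset of $\mathbb P^1$ to $X^\circ$, either $\Gamma_f=1$ or $\operatorname{cl}(\Gamma_f)$ contains some $H_i$.*

*Proof.* A finite subgroup of $\operatorname{Aut}(\mathfrak a)$ normalized by the connected group $\operatorname{Inn}(\mathfrak a)$ centralizes it, and is therefore trivial.

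By (H2), after shrinking $X$ the period map factors through a smooth, topologically locally trivial morphism $X\to X_1$ with connected fibres, where $X_1$ is smooth and quasi-finite over the period image. The monodromy on a fibre is finite and normal in the full monodromy group, hence trivial. So $\mathbb W$ descends to $X_1$, where its period map is generically immersive.

If $f$ is constant in $X_1$, then $\Gamma_f=1$. Otherwise, outside a proper closed set, (H3) for $C=\mathbb P^1$ supplies the hypothesis of Theorem 5 on a compactification of $X_1$. The Zariski closure of each resulting $H_i$ is nontrivial and normalized by $\operatorname{Inn}(\mathfrak a)$. By the first paragraph it has positive dimension. ∎

### 5.2. Rational curves

Suppose that Theorem A fails for $d=1$. Take a sequence $f_\nu$ whose groups $\widehat\Gamma_\nu$ are pairwise nonconjugate.

Choose an irreducible closed subvariety of minimal dimension that contains infinitely many of the images. Replace $X$ by its smooth locus and pass to a subsequence. Removing points from the curves does not change their monodromy groups. Now every proper closed subset of $X$ contains only finitely many of the images.

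Let $\Gamma$ be the monodromy group on this new $X$, and let $G$ be as in (H1). After passing to a subsequence and lifting to a finite étale cover of $X$, we may assume that every $\Gamma_\nu$ surjects onto $\Gamma/(\Gamma\cap G)$.

Let $\pi:G_1\times\dots\times G_s\to G$ be the simply connected cover, with each $G_i$ almost $\mathbb Q$-simple. Put
$$K_i(m)=\{g\in G_i(\mathbb A_f):\pi(g)\in GL_r(\widehat{\mathbb Z}),\ \pi(g)\equiv1\bmod m\},\qquad P_i(m)=\pi(K_i(m)).$$
The $K_i(m)$ are compact and open. By compactness, the image of any open subgroup of $G_i(\mathbb A_f)$ contains some $P_i(m)$. Conjugation by $\Gamma$ permutes the $P_i(m)$.

Choose a maximal set $I$ of indices such that, for some $m$, infinitely many $\widehat\Gamma_\nu$ contain $P_i(m)$ for all $i\in I$. Pass to this subsequence. Each $\Gamma_\nu$ induces the same permutations as $\Gamma$, so $I$ is $\Gamma$-stable by maximality. Put
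$$G'=\prod_{i\in I}G_i,\qquad G''=\prod_{i\notin I}G_i,\qquad\mathfrak a=\operatorname{Lie}G'' .$$

*Claim: all but finitely many $\Gamma_\nu$ act trivially on $\mathfrak a$.*

Suppose not. Apply Proposition 6 to the variation given by (H1). Along a subsequence, the image of $\widehat\Gamma_\nu$ in $\operatorname{Aut}(\mathfrak a)(\mathbb A_f)$ contains a fixed group $H$ from that proposition. By (G1) we may take $H$ finitely generated.

The compact group $P=\prod_{i=1}^sP_i(m)$ contains an arithmetic subgroup of $G$, by (G2). So $\widehat\Gamma\cap P$ has finite index in $\widehat\Gamma$. As $H$ has only finitely many subgroups of bounded index, there is a finite-index subgroup $H^1\subset H$ contained in the image of every $\widehat\Gamma_\nu\cap P$.

For $h\in H^1$ we thus find $\pi(g'g'')\in\widehat\Gamma_\nu$ with $g'\in\prod_{i\in I}K_i(m)$, $g''\in\prod_{i\notin I}K_i(m)$ and $\operatorname{Ad}g''=h$. Since $\pi(g')\in\widehat\Gamma_\nu$, also $\pi(g'')\in\widehat\Gamma_\nu$.

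The commutator map of $G''$ factors through a $\mathbb Q$-morphism $\operatorname{Inn}(\mathfrak a)^2\to G''$. So the commutators of the elements $g''$ generate a subgroup $\Delta\subset G''(\mathbb Q)$ that is independent of $\nu$. It is relatively compact in $G''(\mathbb A_f)$, and $\pi(\Delta)\subset\widehat\Gamma_\nu$. Its adjoint image is $[H^1,H^1]$, so the identity component of its Zariski closure is a nonempty product of factors $G_i$ with $i\notin I$.

By (G3), the groups $\widehat\Gamma_\nu$ contain a fixed $P_i(m')$ with $i\notin I$. This contradicts the maximality of $I$ and proves the claim.

Let $J$ be the kernel of the action on $\mathfrak a$ of the Zariski closure of $\Gamma$. Its identity component is $\pi(G')$. By the claim, $\operatorname{cl}(\Gamma_\nu)\subset J(\mathbb Z)$ for large $\nu$. On the other hand, $\operatorname{cl}(\Gamma_\nu)$ contains the fixed group $GL_r(\mathbb Z)\cap\prod_{i\in I}P_i(m)$, which has finite index in $J(\mathbb Z)$ by (G2). So there are only finitely many possibilities for $\operatorname{cl}(\Gamma_\nu)$, and hence for $\widehat\Gamma_\nu$. This is a contradiction.

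### 5.3. Bounded gonality

For $e\le d$, let $X_e$ be the variety of unordered $e$-tuples of distinct points of $X\times\mathbb A^1$. It carries a variation with fibre $\bigoplus_{i=1}^e\mathbb V_{x_i}$, whose monodromy lies in $\Gamma^e\rtimes S_e$.

Given $f:U\to X$, choose a rational function $\pi$ of degree $e\le d$ on $U$ and a primitive element $a$ for $\mathbb C(U)/\mathbb C(\pi)$. The rule $t\mapsto(f,a)(\pi^{-1}(t))$ maps a dense open subset of $\mathbb P^1$ to $X_e$. Let $\Delta$ be its monodromy group.

Up to conjugacy, $\widehat\Gamma_f$ is the image in the first factor of the stabilizer in $\widehat\Delta$ of the first summand. By §5.2 there are finitely many $\widehat\Delta$ up to conjugacy in $\Gamma^e\rtimes S_e$. Each yields at most $e$ conjugacy classes of groups $\widehat\Gamma_f$. Theorem A follows. ∎

## 6. Abelian varieties and K3 surfaces

### 6.1. Unitary parts

The facts in this subsection go back to Deligne [De1, §4.4]. By [De2, Proposition 1.13], the complexification of a polarizable variation decomposes as $\bigoplus W_i\otimes M_i$. Here the $W_i$ are distinct irreducible local systems, each carrying a complex variation that is unique up to shift, and the $M_i$ are constant Hodge structures. The system $W_i$ is unitary exactly when it has a single Hodge type.

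Apply this to $V_A\oplus V_B$, which has only two Hodge types. If $W_i$ is not unitary, then $M_i$ has a single type. So if $A$ has no unitary part, every flat map $V_A\to V_B$ respects the Hodge structures, and
$$\operatorname{Hom}_K(A,B)=\operatorname{Hom}_{\pi_1}(V_A,V_B). \tag{7}$$
Having no unitary part is unaffected by finite extensions of $K$.

We check the three cases listed in §1. For the first two, we may assume that $A$ is absolutely simple and non-isotrivial, with connected algebraic monodromy group. The centre $E$ of $\operatorname{End}_{\pi_1}(V_A\otimes\mathbb Q)$ consists of Hodge classes and is stable under the Rosati involution. So it is a totally real or CM field. Thus
$$V_A\otimes\mathbb C=\bigoplus_{\sigma:E\to\mathbb C}W_\sigma^{\oplus\mu},$$
where the $W_\sigma$ are Galois conjugate and have dimension at least $2$. They are not all unitary, since the monodromy is infinite and discrete.

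A place that is not of potentially good reduction gives a nontrivial unipotent element. It acts nontrivially on every $W_\sigma$, so none is unitary.

Now suppose that some $W_\sigma$ is unitary, so that $[E:\mathbb Q]\ge2$. If $\mu\ge2$, then $2\dim A\ge8$. If $\mu=1$, then $W_\sigma$ has a single Hodge type, so $\sigma$ is not real. Since $W_{\bar\sigma}$ is also unitary, $[E:\mathbb Q]\ge4$, and again $2\dim A\ge8$.

In the third case the monodromy lies in $SL_2(F)$ and acts faithfully through each real embedding of $F$. A unitary summand would make it abelian, hence finite by (H1). Then $A$ would be isotrivial.

### 6.2. Proof of Theorem B

By Zarhin's trick, $A^\sharp=(A\times B\times A^\vee\times B^\vee)^4$ has a principal polarization over $K$. All principally polarized abelian varieties of this dimension, over all fields containing $\mathbb C$, are pulled back from one family over a quasi-projective base [MFK, Proposition 7.3]. Stratify the base into smooth connected varieties and apply Theorem A. For a suitable basis of $V_{A^\sharp}$, the closure of the monodromy group $\Gamma^\sharp$ belongs to a finite list.

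This closure determines the $\mathbb Z$-span $R$ of $\Gamma^\sharp$, which is an order in a semisimple $\mathbb Q$-algebra. Both $V_A$ and $V_B$ are $R$-lattices of rank $2g$. By the Jordan–Zassenhaus theorem there are finitely many such lattices up to isomorphism. The Galois action on torsion is the action of $\widehat{\Gamma^\sharp}\subset R\otimes\widehat{\mathbb Z}$. Hence:

> For suitable bases of $V_A$ and $V_B$, the joint Galois image in $GL_{2g}(\widehat{\mathbb Z})^2$ belongs to a finite list depending only on $g$ and $d$.

This proves (1).

By (7), the member of the list determines $\operatorname{End}_K(A)$. All geometric endomorphisms are defined over $K(A[3])$ [Si]. So $\operatorname{End}_L(A)=\operatorname{End}_{K'}(A)$ for an extension $K'/K$ of degree at most $|GL_{2g}(\mathbb F_3)|$. This proves (2).

The member of the list also determines $\operatorname{Hom}_K(A,B)$ as a group of integer matrices. Choosing one matrix of nonzero determinant, whenever one exists, proves (3).

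For (4), consider the members of the list on which the two trace functions differ. In each, choose an integral element with different traces, and take $N$ larger than the absolute values of all these differences. If $A[m]\cong B[m]$ with $m>N$, the two trace functions must be equal. By semisimplicity $V_A\otimes\mathbb Q\cong V_B\otimes\mathbb Q$, and (7) gives an isogeny. ∎

**Proof of Corollary D.** Passing to level $3$ multiplies the gonality by a factor bounded in terms of $g$. It produces a non-isotrivial abelian scheme with multiplication by $F$, which has no unitary part. If its generic geometric endomorphism algebra is $F$, then $F$ belongs to a finite list by Theorem B(2). ∎

**Example 7.** This classical construction of Shimura shows that Theorem B(2) needs a hypothesis beyond the absence of isotrivial factors.

Let $\mathcal B$ be a quaternion algebra over a real quadratic field $F$, split at exactly one real place. Let $\mathcal O$ be an order, and $\Gamma$ a torsion-free finite-index subgroup of its norm-one units. Left multiplication on $\mathcal O$ defines a local system of rank $8$ on the Shimura curve $U=\Gamma\backslash\mathfrak H$.

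Let $\xi\in\mathcal O$ have reduced trace zero and generate a CM extension $E/F$. On the factor $M_2(\mathbb R)$ of $\mathcal O\otimes\mathbb R$, use the usual varying complex structure, acting on the left. On the other factor, use right multiplication by $\pm\xi/|\xi|$. For suitable signs, $\pm\operatorname{Tr}_{F/\mathbb Q}\operatorname{trd}(x\xi\bar y)$ is a polarization.

We obtain a non-isotrivial abelian fourfold over the fixed field $\mathbb C(U)$. Its geometric endomorphism algebra is the centralizer of $\xi$ in $\mathcal B$, namely $E$. In particular it is absolutely simple, and infinitely many fields $E$ occur.

### 6.3. Proof of Theorem C

By Minkowski's bound, after an extension of bounded degree the Galois action on $\operatorname{NS}(S_{\bar K})$ is trivial. Spread $S$ out over a curve $U$, and let $T\subset H^2$ be the orthogonal complement of this lattice. It is even, of signature $(2,b)$ with $b\le19$, and the monodromy acts trivially on $T^\vee/T$.

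At a very general point, $T_{\mathbb Q}$ is an irreducible Hodge structure. By the theorem of the fixed part, its monodromy invariants are zero or everything. In the second case the periods are constant, and $S$ is isotrivial by Torelli. So $T$ has no nonzero invariants.

By [Ni, Theorem 1.12.4], $T$ embeds primitively in the even unimodular lattice $\Lambda$ of signature $(2,42)$. The monodromy extends to $\Lambda$, acting trivially on the negative definite lattice $T^\perp$. Giving $T^\perp$ type $(1,1)$, we obtain a polarized variation of K3 type with fibre $\Lambda$.

After another extension of bounded degree, its monodromy is trivial modulo $3$. By Borel's algebraicity theorem, it is then pulled back along a morphism from $U$ to the level-$3$ orthogonal modular variety of $\Lambda$. This variety is independent of $S$.

Theorem A leaves finitely many possibilities for the closure of the monodromy in $O(\Lambda\otimes\widehat{\mathbb Z})$, up to $O(\Lambda)$-conjugacy. The closure determines $T$ as the orthogonal complement of its invariants. Hence $|\operatorname{disc}\operatorname{NS}(S_{\bar K})|=|\operatorname{disc}T|$ is bounded, and there are only finitely many lattices of bounded rank and discriminant.

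Finally, $\operatorname{Br}(S_{\bar K})\cong\operatorname{Hom}(T,\mathbb Q/\mathbb Z)$ equivariantly. Its invariants over the extended field are determined by the closure of the monodromy. They are finite because $T$ has no nonzero invariants, and they contain the invariants over $K$. ∎
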